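\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Lem]{Remark}
\newtheorem*{Que}{Question}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\vep}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}

\begin{document}

\title{The optimal rate of asymptotic $h$-expansiveness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the $\vep$-tail entropy and the $\vep$-local volume growth of an arbitrary $C^\infty$ map in terms of the size of its derivatives. The bound is optimal, leading constant included, in the analytic class and in every non quasi-analytic Denjoy--Carleman class. For an analytic map in dimension $m$ it reads $h^*(f,\vep)\le (mR(f)\log 2+o(1))/|\log\vep|$, where $R(f)$ is the growth rate of $\|Df^n\|$. This removes the factor $\log|\log\vep|$ from the estimate conjectured by Yomdin and proved by Binyamini and Novikov. The proof approximates the iterates by polynomials on dynamical balls and uses no reparametrization.
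\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\emph{Tail entropy.}
Let $f$ be a smooth self-map of a compact boundaryless Riemannian manifold $M$ of dimension $m$. Its dynamical balls are the sets
$$B_n(f,x,\vep)=\{y\in M:\ d(f^ix,f^iy)<\vep\text{ for }0\le i<n\}.$$
Write $r_n(f,E,\delta)$ for the least number of balls $B_n(f,\cdot,\delta)$ needed to cover a set $E$. The $\vep$-tail entropy, which goes back to Bowen \cite{Bow} and Misiurewicz \cite{Mis76}, is
$$h^*(f,\vep)=\lim_{\delta\to0}\limsup_{n\to\infty}\frac1n\log\sup_{x\in M}r_n(f,B_n(f,x,\vep),\delta).$$
It controls the error made when the topological entropy, or the entropy of any invariant measure, is computed at resolution $\vep$. When it tends to zero with $\vep$, the map is called asymptotically $h$-expansive.\\

\emph{Local volume growth.}
For $1\le l\le m$, an $l$-disk is a $C^\infty$ embedding $\sigma:[0,1]^l\to M$. The geometric counterpart of $h^*(f,\vep)$ is
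$$v_l^*(f,\vep)=\sup_{\sigma}\limsup_{n\to\infty}\frac1n\log^+\sup_{x\in M}\int_{\sigma^{-1}B_n(f,x,\vep)}\|\Lambda^lD(f^{n-1}\circ\sigma)\|.$$

\medskip
\emph{Yomdin's theory.}
Put $R(f)=\lim_n\frac1n\log^+\|Df^n\|_\infty$. For a $C^r$ map, Yomdin \cite{Yom87} and Buzzi \cite{Buz} proved respectively that
\begin{equation}\label{YB}
\lim_{\vep\to0}v_l^*(f,\vep)\le\frac{lR(f)}r\qquad\text{and}\qquad\lim_{\vep\to0}h^*(f,\vep)\le\frac{mR(f)}r .
\end{equation}
Both limits therefore vanish for $C^\infty$ maps. The proofs rest on the Yomdin--Gromov Algebraic Lemma \cite{Gr87}, which covers a semi-algebraic set by a controlled number of $C^r$ charts.\\

\emph{Known rates of convergence.}
For analytic surface maps Yomdin \cite{Yom91} bounded $v_1^*(f,\vep)$ by
\begin{equation}\label{old}
C(f)\,\frac{\log|\log\vep|}{|\log\vep|},
\end{equation}
and he conjectured the same rate in all dimensions. Burguet, Liao and Yang \cite{BLY} obtained a rate for ultradifferentiable maps. They require the weight defining the class to be \emph{admissible}, that is, large compared with the constants of the Algebraic Lemma, and no admissible weight yields a rate better than (\ref{old}). Binyamini and Novikov \cite{BN} then showed that these constants grow polynomially. This gave (\ref{old}) for $h^*$ and for all $v_l^*$, for analytic maps in any dimension. To our knowledge it is the best general bound so far.

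The examples of \cite{BLY} show that (\ref{old}) is essentially sharp in a class larger than the analytic one. For analytic maps the known lower bound is of order $1/|\log\vep|$, and comes from homoclinic tangencies \cite{BLY}. The same paper proves a matching upper bound for $C^2$ multimodal interval maps, and asks whether polynomial maps in higher dimensions also have the rate $1/|\log\vep|$.\\

\emph{Polynomial approximation on dynamical balls.}
We show that (\ref{YB}) holds, up to a small error, at each fixed scale $\vep$, once $r$ is replaced by an explicit number $\Gamma(\vep)$. For analytic maps $\Gamma(\vep)\sim\log_2(1/\vep)$. In particular the true rate for these maps is $1/|\log\vep|$.

The method is different from that of the works above. We prove that, on a dynamical ball of radius $\vep$, the iterate $f^n$ is uniformly close to a \emph{single} polynomial of degree about $e^{nR(f)/\Gamma(\vep)}$. Nothing is required of this polynomial outside the ball, so the shape of the ball plays no role. We then count as one does for polynomial maps, in the spirit of Gromov \cite{Gr03}, using the theorems of B\'ezout and Warren \cite{War}.

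\section{Statements of results}

\subsection{The rate for an arbitrary weight}
\subsubsection{Weights and classes}
We keep the terminology of \cite{BLY}. A weight is a sequence $\cM=(M_j)_{j\ge0}$ of positive numbers with $M_0\ge1$. It is logarithmically convex if $M_j/M_{j-1}$ is nondecreasing. Such a weight is non quasi-analytic if $\sum_jM_{j-1}/M_j<\infty$.

Let $R_{inj}$ be the injectivity radius of $M$. For $x\in M$ we consider the map $f_x=\exp_{fx}^{-1}\circ f\circ\exp_x$, written in orthonormal frames, on the ball of radius
$$\rho(f)=\frac{R_{inj}}{2\max(1,\|Df\|_\infty)}.$$
We write $f\in C_V^\cM(M)$ if, for all $x$ and all $j\ge0$, the partial derivatives of order $j+1$ of the components of $f_x$ are bounded by $M_j$. We write $f\in C_U^\cM(M)$ if this holds for the weight $(b^{j+1}M_j)_j$ for some $b\ge1$. Every $C^\infty$ map belongs to some $C_V^\cM(M)$. When the metric is analytic, analytic and Gevrey maps belong to the classes $C_U^\cM(M)$ with $M_j=(j!)^s$, $s\ge1$.

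\subsubsection{Smoothness at a given scale}
For $\vep>0$ and integers $k\ge2$ we set
\begin{equation}\label{Gamma}
w_k(\vep)=\min_{0\le j<k}\frac{M_j}{M_0}\Big(\frac\vep k\Big)^j,\qquad
\Gamma_\cM(\vep)=\inf_{k\ge2}\frac{\log(1/w_k(\vep))}{\log k}.
\end{equation}
Roughly, $w_k(\vep)$ is the largest slope of a function of the class with $k$ monotone branches in an interval of length $\vep$. The number $\Gamma_\cM(\vep)$ is the largest $\gamma$ such that $w_k(\vep)\le k^{-\gamma}$ for all $k\ge2$. It is nonincreasing in $\vep$, and replacing $M_j$ by $ab^jM_j$ changes it into $\Gamma_\cM(b\vep)$. Moreover $\Gamma_\cM(\vep)\to\infty$ as $\vep\to0$: given an integer $r\ge1$, take $j=r$ in (\ref{Gamma}) when $k>r$, and $j=1$ otherwise.

\subsubsection{Main result}
Below, $o(1)$ refers to the limit $\vep\to0$ and may depend on the map and on the weight.

\begin{main}\label{A}
There is a constant $C_m$, depending only on $m$, with the following property. Let $\cM$ be any weight and let $f\in C_V^\cM(M)$. If $0<2\sqrt m\,\vep<\rho(f)$ and $\gamma:=\Gamma_\cM(6m\vep)-\log_2(C_mM_0)>2$, then for $1\le l\le m$
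\begin{equation}\label{explicit}
v_l^*(f,\vep)\le\frac{l\log(1+\|Df\|_\infty)}{\gamma},\qquad h^*(f,\vep)\le\frac{m\log(1+\|Df\|_\infty)}{\gamma}.
\end{equation}
Moreover,
\begin{equation}\label{asymp}
v_l^*(f,\vep)\le\frac{lR(f)+o(1)}{\Gamma_\cM(6m\vep)},\qquad h^*(f,\vep)\le\frac{mR(f)+o(1)}{\Gamma_\cM(6m\vep)}.
\end{equation}
\end{main}

For $f\in C_U^\cM(M)$ we get (\ref{asymp}) with $6m$ replaced by a constant depending on $f$. The rate is of order $1/|\log\vep|$ as soon as the number
$$B(\cM)=\max\Big(\log2,\ \limsup_{j\to\infty}\frac{\log M_j}{j^2}\Big)$$
is finite.

\begin{maincor}\label{B}
If $B(\cM)<\infty$ and $f\in C_U^\cM(M)$, then
$$v_l^*(f,\vep)\le\frac{lR(f)B(\cM)+o(1)}{|\log\vep|},\qquad h^*(f,\vep)\le\frac{mR(f)B(\cM)+o(1)}{|\log\vep|}.$$
In particular every analytic or Gevrey map of a compact analytic manifold satisfies
$$v_l^*(f,\vep)\le\frac{lR(f)\log2+o(1)}{|\log\vep|},\qquad h^*(f,\vep)\le\frac{mR(f)\log2+o(1)}{|\log\vep|}.$$
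\end{maincor}

\begin{Rem}\label{compare}
The main theorem of \cite{BLY} concerns logarithmically convex weights which are admissible with some parameter $D$. It bounds $h^*(f,\vep)$ by $(2D+1)m\log M_0/G_\cM(|\log\vep|/2)$, where $G_\cM(t)$ is the largest $j$ with $M_j\le M_0e^{jt}$, and similarly for $v_l^*$. Admissibility forces $G_\cM(t)=O(t/\log t)$. By Lemma \ref{est}(iii) below we then have $\Gamma_\cM(6m\vep)\ge G_\cM(|\log\vep|/2)$ for small $\vep$. So (\ref{asymp}) gives that bound with $R(f)+o(1)$ in place of $(2D+1)\log M_0$.
\end{Rem}

\begin{Rem}
The proof uses $f$ only near the orbit of the center of the dynamical ball. It applies unchanged to a compact invariant set of a map defined on an open subset of $\RR^m$. Hence polynomial maps of $\RR^m$ have the rate $O(1/|\log\vep|)$ on compact invariant sets, which answers the question of \cite{BLY} recalled above.
\end{Rem}

\subsection{Surface diffeomorphisms}
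Here the factor $m=2$ can be dropped.

\begin{maincor}\label{C}
Let $f\in C_U^\cM(M)$ be a diffeomorphism of a surface. Then, for some constant $C=C(f,\cM)$,
$$h^*(f,\vep)\le\frac{R(f)+o(1)}{\Gamma_\cM(C\vep)}.$$
\end{maincor}

\subsection{Sharpness}
Let $\TT=\RR/2\pi\ZZ$, and give $\TT^m$ the flat metric. In contrast with the sharpness theorem of \cite{BLY}, the maps below do not depend on $\vep$.

\begin{main}\label{D}
Let $\cM$ be a logarithmically convex, non quasi-analytic weight. Every sequence of scales $\vep\to0$ has a subsequence along which the following holds.
\begin{itemize}
\item[(i)] For each $m$ there is $f\in C_U^\cM(\TT^m)$ with $R(f)>0$ such that, for $1\le l\le m$,
$$v_l^*(f,\vep)\ge\frac{lR(f)-o(1)}{\Gamma_\cM(\vep)},\qquad h^*(f,\vep)\ge\frac{mR(f)-o(1)}{\Gamma_\cM(\vep)}.$$
\item[(ii)] For each $\eta>0$ there is an area preserving diffeomorphism $f\in C_U^\cM(\TT^2)$ with $R(f)>0$ such that
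$$h^*(f,\vep)\ge\frac{(1-\eta)R(f)-o(1)}{\Gamma_\cM(\vep)}.$$
\end{itemize}
If $M_j\ge(j!)^4$ for all $j$, the maps can be chosen so that these inequalities hold as $\vep\to0$ through all positive values.
\end{main}

\begin{maincor}\label{E}
Let $\cM$ be logarithmically convex and non quasi-analytic. All maps in $C_U^\cM(\TT^m)$ satisfy $h^*(f,\vep)=O(1/|\log\vep|)$ if and only if $B(\cM)<\infty$. In that case the constant $B(\cM)$ in Corollary \ref{B} cannot be lowered.
\end{maincor}

The analytic class needs a separate construction.

\begin{main}\label{F}
There is $a\in[8,10]$ such that, for all $1\le l\le m$, the map $f(x_1,\dots,x_m)=(a\sin x_1,\dots,a\sin x_m)$ of $\TT^m$, for which $R(f)=\log a$, satisfies
\begin{align*}
\limsup_{\vep\to0}|\log\vep|\,v_l^*(f,\vep)&=lR(f)\log2,\\
\limsup_{\vep\to0}|\log\vep|\,h^*(f,\vep)&=mR(f)\log2 .
\end{align*}
\end{main}

This map belongs to $C_U^\cM(\TT^m)$ for every logarithmically convex $\cM$. Among such weights, the sharpness of (\ref{asymp}) is thus left open only for the quasi-analytic ones with $B(\cM)>\log2$. These are very irregular: they satisfy each of $M_j<j^{2j}$ and $M_j>2^{j^2}$ infinitely often. We also leave open the following refinement.

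\begin{Que}
Can $mR(f)$ be replaced in (\ref{asymp}) by the supremum, over invariant measures, of the sum of the positive Lyapunov exponents? For related problems in finite smoothness see \cite{Bur,LTTY,LY}.
\end{Que}

\section{Rate of convergence for an arbitrary weight}

\subsection{An approximation seminorm}
Fix $\gamma>0$ and a nonempty bounded set $X\subset\RR^l$. For a bounded map $u:X\to\RR^m$ and a real number $t>0$ we put
$$E_t(u)=\inf_{\deg q\le t}\ \sup_X|u-q|,\qquad [u]_\gamma=\sup_{t>0}t^\gamma E_t(u)\in[0,\infty].$$
Here $q$ runs over polynomial maps $\RR^l\to\RR^m$, and $|\cdot|$ is the Euclidean norm. This is the seminorm of a classical approximation space \cite[Chapter 7]{DL}. It vanishes on constants, and $[Au]_\gamma\le\|A\|[u]_\gamma$ for linear $A$. Each $E_t$ is a seminorm dominated by the supremum norm, so $[\sum_ku_k]_\gamma\le\sum_k[u_k]_\gamma$ for uniformly convergent series.

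The next estimate is an analogue of Moser's tame estimate for compositions. What matters is that it is linear in $[u]_\gamma$ and does not depend on $X$.

\begin{Lem}\label{comp}
Let $P:\RR^m\to\RR^m$ be a polynomial map of degree at most $k$, where $k\ge1$. Let $\Lip(P)$ be its Lipschitz constant on the closed unit ball. If $|u|\le1/2$ on $X$, then
$$[P\circ u]_\gamma\le k^\gamma\Lip(P)\,[u]_\gamma .$$
\end{Lem}

\begin{proof}
The zero polynomial approximates $u$ within $1/2$. In the definition of $E_{t/k}(u)$ we may therefore consider only those $q$ with $\sup_X|u-q|\le1/2$. Such a $q$ maps $X$ into the closed unit ball, and $P\circ q$ has degree at most $t$. Hence $E_t(P\circ u)\le\Lip(P)E_{t/k}(u)$. Now multiply by $t^\gamma$.
\end{proof}

To apply this to smooth maps we expand them in Chebyshev polynomials $T_n(\cos\theta)=\cos n\theta$. The estimate is standard. We include the proof because the constant must not depend on the order of differentiation. Write $|g|_r$ for the largest supremum norm of a partial derivative of order $r$ of a component of $g$.

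\begin{Lem}\label{cheb}
Every $C^\infty$ map $g:[-1,1]^l\to\RR^m$ is the sum of a $C^1$ convergent series $\sum_{k\ge0}P_k$, where $\deg P_k\le k$ and
$$\|P_k\|_\infty+\|DP_k\|_\infty\le C\,k^{l+1}(el/k)^r|g|_r\qquad\text{for all }1\le r\le k.$$
The constant $C$ depends only on $l$ and $m$.
\end{Lem}

\begin{proof}
We may assume that $g$ is real valued. For a multi-index $\alpha$ let $T_\alpha(y)=\prod_iT_{\alpha_i}(y_i)$ and
$$c_\alpha(g)=\Big(\frac2\pi\Big)^l\int_{[0,\pi]^l}g(\cos\theta_1,\dots,\cos\theta_l)\prod_i\cos(\alpha_i\theta_i)\,d\theta .$$
Fourier expansion gives $g=\sum_kP_k$ with $P_k=\sum_{|\alpha|=k}2^{-z(\alpha)}c_\alpha(g)T_\alpha$, where $z(\alpha)$ is the number of zero entries of $\alpha$. If $\alpha_i\ge1$, integration by parts gives
$$c_\alpha(g)=\frac{c_{\alpha-e_i}(\partial_ig)-c_{\alpha+e_i}(\partial_ig)}{2\alpha_i}.$$
Let $A_k(g)=\sup_{|\alpha|\ge k}|c_\alpha(g)|$. Choosing $i$ with $\alpha_i\ge k/l$ we find, for $k\ge1$, that $A_k(g)\le\frac lk\max_iA_{k-1}(\partial_ig)$. After $r$ steps,
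$$A_k(g)\le\frac{2^l\,l^r\,|g|_r}{k(k-1)\cdots(k-r+1)}\le2^l(el/k)^r|g|_r ,$$
because the denominator is at least $(k!)^{r/k}\ge(k/e)^r$. There are at most $(k+1)^{l-1}$ indices with $|\alpha|=k$. For each of them $|T_\alpha|\le1$ and $\|DT_\alpha\|\le k^2$ on the cube. The estimate follows, and $r=l+3$ gives the $C^1$ convergence.
\end{proof}

\subsection{The iterates on a dynamical ball}
Let $f\in C_V^\cM(M)$ and $2\sqrt m\,\vep<\rho(f)$. Fix $x\in M$ and $n\ge1$, and choose orthonormal frames at the points $x_i=f^ix$. Let $\sigma:X\to B_n(f,x,\vep)$ be any map, and put
\begin{equation}\label{ui}
u_i=\frac1{2\vep}\exp_{x_i}^{-1}\circ f^i\circ\sigma\quad(0\le i<n),\qquad g_i(y)=\frac{f_{x_i}(2\vep y)}{2\vep}.
\end{equation}
Then $|u_i|\le1/2$, the map $g_i$ is defined on $[-1,1]^m$, and $u_{i+1}=g_i\circ u_i$ for $i<n-1$.

\begin{Prop}\label{iter}
There is a constant $C_m\ge2^{m+2}$, depending only on $m$, with the following property. Suppose that $\|Df^i\|_\infty\le K\lambda^i$ for all $i\ge0$. Let $s\ge m+2$ be such that $\gamma:=\Gamma_\cM(6m\vep)-s>0$, and put $\kappa=C_mM_02^{-s}$. Then
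$$[u_i]_\gamma\le K(\lambda+K\kappa)^i\,[u_0]_\gamma\qquad(0\le i<n).$$
\end{Prop}

\begin{proof}
Expand $g_i=\sum_kP_k$ by Lemma \ref{cheb}. We have $|g_i|_{j+1}\le(2\vep)^jM_j$ and $2e<6$. Taking $r=j+1$ and minimizing over $j<k$, we get for $k\ge2$
$$\|DP_k\|_\infty\le CM_0k^mw_k(6m\vep)\le CM_0k^{m-\gamma-s},$$
where $C$ depends only on $m$. The nonlinear part $N_i=g_i-D_0g_i$ differs by a constant from $\sum_{k\ge2}(P_k-D_0P_k)$. Lemma \ref{comp} then gives
$$[N_i\circ u_i]_\gamma\le2CM_0\sum_{k\ge2}k^{m-s}\,[u_i]_\gamma\le\kappa\,[u_i]_\gamma$$
for a suitable $C_m$, since $\sum_{k\ge2}k^{m-s}\le2^{m+2-s}$. Now
$$u_i=D_{x_0}f^i\,u_0+\sum_{j<i}D_{x_{j+1}}f^{i-1-j}\,(N_j\circ u_j),$$
and therefore
$$[u_i]_\gamma\le K\lambda^i[u_0]_\gamma+K\kappa\sum_{j<i}\lambda^{i-1-j}[u_j]_\gamma .$$
We conclude by induction on $i$, using the identity
$K\kappa\sum_{j<i}\lambda^{i-1-j}(\lambda+K\kappa)^j=(\lambda+K\kappa)^i-\lambda^i$.
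\end{proof}

\subsection{Separated sets and volumes}
The next two lemmas show that a bounded map with $[u]_\gamma\le\Delta^\gamma$ behaves like a polynomial of degree $\Delta$. The first uses Warren's theorem \cite{War}: if $N\ge m$ and $t\ge1$, then $N$ real polynomials of degree at most $t$ on $\RR^m$ realize at most $(4etN/m)^m$ sign sequences in $\{-1,1\}^N$.

\begin{Lem}\label{sep}
Let $X\subset\RR^m$, $\Delta\ge1$ and $0<\delta\le1$. Suppose that $u_0,\dots,u_{n-1}:X\to\RR^m$ satisfy $|u_i|\le1/2$ and $[u_i]_\gamma\le\Delta^\gamma$. Let $Y\subset X$ be a finite set such that $\max_i|u_i(y)-u_i(y')|\ge\delta$ for all distinct $y,y'\in Y$. Then $\sharp Y\le C(m,\gamma,\delta)(n\Delta)^m$.
\end{Lem}

\begin{proof}
Let $\eta=\delta/(4\sqrt m)$ and $t=\Delta(2/\eta)^{1/\gamma}$. Choose polynomial maps $q_i=(q_i^1,\dots,q_i^m)$ of degree at most $t$ with $|u_i-q_i|\le\eta$ on $X$. In particular $|q_i|<1$ on $X$. Choose a set $G$ of at most $3/\eta$ points which cuts $[-1,1]$ into intervals shorter than $\eta$ and contains none of the values $q_i^a(y)$, $y\in Y$.

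Consider the $mn\,\sharp G$ polynomials $q_i^a-\tau$ with $\tau\in G$. Suppose that each has the same sign at two points $y,y'\in Y$. Then $|u_i(y)-u_i(y')|\le(2+\sqrt m)\eta<\delta$ for all $i$, so $y=y'$. Warren's theorem gives $\sharp Y\le(12etn/\eta)^m$.
\end{proof}

\begin{Lem}\label{vol}
Let $X\subset\RR^l$ be open, $\Delta\ge1$ and $\gamma>2$. If a $C^1$ map $u:X\to\RR^m$ satisfies $|u|\le1/2$ and $[u]_\gamma\le\Delta^\gamma$, then
$$\int_X\|\Lambda^lDu\|\le\binom ml\,(2^{\gamma+4}\Delta)^l .$$
\end{Lem}

\begin{proof}
For $j\ge0$ choose $Q_j$ of degree at most $2^j\Delta$ with $|u-Q_j|\le2^{1-j\gamma}$ on $X$. Put $q_0=Q_0$ and $q_j=Q_j-Q_{j-1}$. Then $u=\sum_jq_j$ and $|q_j|\le2^{\gamma+2-j\gamma}$ on $X$. On any closed cube contained in $X$, Markov's inequality gives $\|Dq_j\|=O(2^{j(2-\gamma)})$. So the series may be differentiated term by term. For components $a_1<\dots<a_l$ we obtain, at every point of $X$,
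$$|du^{a_1}\wedge\dots\wedge du^{a_l}|\le\sum_{j_1,\dots,j_l}|dq_{j_1}^{a_1}\wedge\dots\wedge dq_{j_l}^{a_l}| .$$

The polynomial map $(q_{j_1}^{a_1},\dots,q_{j_l}^{a_l})$ sends $X$ into a box of volume $\prod_i2^{\gamma+3-j_i\gamma}$. By B\'ezout's theorem, each point has at most $\prod_i(2^{j_i}\Delta)$ preimages at which the Jacobian is nonzero. The area formula then gives
$$\int_X|du^{a_1}\wedge\dots\wedge du^{a_l}|\le\Big(2^{\gamma+3}\Delta\sum_{j\ge0}2^{j(1-\gamma)}\Big)^l\le(2^{\gamma+4}\Delta)^l .$$
It remains to sum over $a_1<\dots<a_l$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Take $K,\lambda,s,\gamma,\kappa$ as in Proposition \ref{iter}, with $\gamma>2$ and $\theta:=\lambda+K\kappa\ge1$. We claim that
\begin{equation}\label{general}
v_l^*(f,\vep)\le\frac{l\log\theta}\gamma,\qquad h^*(f,\vep)\le\frac{m\log\theta}\gamma .
\end{equation}
In this proof $C$ denotes constants which do not depend on $x$ or $n$. We use that the maps $\exp_y$, $y\in M$, are uniformly Lipschitz on the ball of radius $\vep$.

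For the entropy, let $X=(2\vep)^{-1}\exp_x^{-1}B_n(f,x,\vep)$ and $\sigma=\exp_x(2\vep\,\cdot)$ in (\ref{ui}). Then $u_0$ is the identity of $X$, so $[u_0]_\gamma\le1/2$. By Proposition \ref{iter}, Lemma \ref{sep} applies with $\Delta=C\theta^{n/\gamma}$. Thus, for fixed $\delta$, an $(n,\delta)$-separated subset of $B_n(f,x,\vep)$ has at most $Cn^m\theta^{nm/\gamma}$ points. A maximal separated subset is spanning, and the second inequality in (\ref{general}) follows.

For the volume, let $\sigma$ be an $l$-disk and $X=(0,1)^l\cap\sigma^{-1}B_n(f,x,\vep)$, which we may assume nonempty. Multiply $\exp_x^{-1}$ by a fixed radial cutoff equal to $1$ on the $\vep$-ball. This extends $u_0$ to a $C^\infty$ map on $[0,1]^l$, each derivative of which is bounded independently of $x$ and $n$. Apply Lemma \ref{cheb} to this extension, after an affine change of variables, with $r=\lceil\gamma\rceil+l+2$. We get $E_t(u_0)\le Ct^{-\gamma}$ for $t\ge r$. Since $E_t(u_0)\le1/2$ for all $t$, it follows that $[u_0]_\gamma\le C$. Proposition \ref{iter} and Lemma \ref{vol} now give
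$$\int_X\|\Lambda^lD(f^{n-1}\circ\sigma)\|\le C\int_X\|\Lambda^lDu_{n-1}\|\le C\theta^{nl/\gamma}.$$
This proves (\ref{general}).

To obtain (\ref{explicit}), take $K=1$, $\lambda=\|Df\|_\infty$ and $s=\log_2(C_mM_0)$, so that $\kappa=1$. To obtain (\ref{asymp}), fix $\lambda>e^{R(f)}$ and a corresponding $K$, and take $s=\Gamma_\cM(6m\vep)^{1/2}$. As $\vep\to0$ we have $\theta\to\lambda$ and $\gamma\sim\Gamma_\cM(6m\vep)$. Finally let $\lambda$ decrease to $e^{R(f)}$. \hfill$\Box$

\subsection{Estimates of $\Gamma_\cM$: proof of Corollary \ref{B}}

\begin{Lem}\label{est}
Let $0<\vep<1$.
\begin{itemize}
\item[(i)] If $B\ge\log2$ and $M_j\le KM_0e^{Bj^2}$ for all $j\ge0$, then
$$\Gamma_\cM(\vep)\ge|\log\vep|/B-1-\log_2K.$$
\item[(ii)] If $\cM$ is logarithmically convex, then $\limsup_{\vep\to0}|\log\vep|/\Gamma_\cM(\vep)=B(\cM)$.
\item[(iii)] If $\cM$ is logarithmically convex, $M_j^{1/j}\to\infty$ and $0<b\sqrt\vep\le1$, then
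$$\Gamma_\cM(b\vep)\ge\min\big(G_\cM(|\log\vep|/2),\,-\log_2(b\sqrt\vep)\big).$$
\end{itemize}
\end{Lem}

\begin{proof}
We may assume that $M_0=1$.

(i) Let $r=\lfloor|\log\vep|/B\rfloor$, so that $M_j\vep^j\le Ke^{-Bj(r-j)}$. If $k>r$ we take $j=r$ in (\ref{Gamma}). If $k\le r$ we take $j=k-1$ and use $e^{Bj}\ge2^{k-1}\ge k$. In both cases $w_k(\vep)\le Kk^{-r}\le k^{\log_2K-r}$.

(ii) By (i) the upper limit is at most $B(\cM)$. The term $k=2$ in (\ref{Gamma}) shows that it is at least $\log2$. Suppose now that $\Gamma_\cM(\vep)\ge|\log\vep|/B$ for all small $\vep$. We must show that $\limsup_j j^{-2}\log M_j\le B$.

The function $\omega(t)=\sup_j(jt-\log M_j)$ is nonnegative and nondecreasing. For large $k$,
$$\omega(2\log k)\ge-\log w_k(1/k)\ge(\log k)^2/B.$$
Hence $\omega(t)\ge(t-1)^2/4B$ for $t$ larger than some $t_0$. By convexity, $\log M_j=jt-\omega(t)$ for $t=\log(M_{j+1}/M_j)$. Therefore $\log M_j\le\max(jt_0,\,Bj^2+j)$.

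(iii) Let $r=G_\cM(|\log\vep|/2)$ and $j=\min(r,k-1)$. Since $M_j^{1/j}$ is nondecreasing, $w_k(b\vep)\le(b\sqrt\vep/k)^j$. This is at most $k^{-r}$ if $j=r$, and at most $(b\sqrt\vep)^{\log_2k}$ if $j=k-1$.
\end{proof}

The first part of Corollary \ref{B} follows from (\ref{asymp}) and Lemma \ref{est}(i), applied with any $B>B(\cM)$. The second part does not depend on the metric, since a change of metric only multiplies $\vep$ by a bounded factor. We may thus take an analytic metric, and $B(\cM)=\log2$ when $M_j=(j!)^s$. \hfill$\Box$

\subsection{Surface diffeomorphisms: proof of Corollary \ref{C}}
Newhouse's local entropy of an ergodic measure $\mu$ is
$$h_{\loc}(\mu,\vep)=\lim_{\eta\to0}\ \inf_{\mu(E)\ge1-\eta}\ \lim_{\delta\to0}\limsup_{n\to\infty}\frac1n\log\sup_{y\in E}r_n(f,E\cap B_n(f,y,\vep),\delta).$$
For a smooth surface diffeomorphism, $h_{\loc}(\mu,\vep)\le v_1^*(f,2\vep)$ (\cite{New}; see \cite[Section 1]{BLY} for this form). Corollary \ref{C} therefore follows from Theorem \ref{A} with $l=1$ and from the next lemma. The lemma is a fixed scale version of Downarowicz's tail variational principle \cite{Dow}.

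\begin{Lem}
We have $h^*(f,\vep)\le\sup_\mu h_{\loc}(\mu,3\vep)$, where $\mu$ runs over the ergodic measures.
\end{Lem}

\begin{proof}
Let $F=f\times f$ act on the compact set $Z=\{(x,y):d(f^ix,f^iy)\le\vep\text{ for all }i\ge0\}$, with projections $\pi_1,\pi_2$. We have
$$h^*(f,\vep)\le\sup_xh(F,\pi_1^{-1}x)=\sup_{\nu\text{ ergodic}}h_\nu(F\,|\,\pi_1).$$
The inequality is \cite[Proposition 2.2]{Bow}, and the equality is the conditional variational principle \cite{LW,DS}. Fix $\nu$ and let $\mu=\pi_2\nu$. Then $h_\nu(F\,|\,\pi_1)$ is the supremum of $\lim_n\frac1nH_\nu(\pi_2^{-1}P^n\,|\,\pi_1)$ over the finite partitions $P$ of $M$ with $\mu(\partial P)=0$. Here $P^n=\bigvee_{i<n}f^{-i}P$.

Fix such a $P$, a number $\eta>0$ and a set $E$ with $\mu(E)\ge1-\eta$. For small $\delta$, the set $U$ of points whose $2\delta$-ball meets two atoms of $P$ has measure at most $\eta^2$. Let $E_n$ be the set of points of $E$ which visit $U$ at most $\eta n$ times before time $n$. Then $\mu(E_n)\ge1-2\eta$.

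For each $x$, the set $\{y\in E_n:(x,y)\in Z\}$ lies in the ball $B_n(f,y,3\vep)$ around any of its points. Also, a ball $B_n(f,\cdot,\delta)$ which meets $E_n$ meets at most $(\sharp P)^{\eta n}$ atoms of $P^n$. Conditioning on whether $y\in E_n$, we get
$$H_\nu(\pi_2^{-1}P^n\,|\,\pi_1)\le\log2+\log\sup_{y\in E}r_n(f,E\cap B_n(f,y,3\vep),\delta)+3\eta n\log\sharp P .$$
Divide by $n$ and let $n\to\infty$, then $\delta\to0$. Finally take the infimum over $E$ and let $\eta\to0$.
\end{proof}

\section{Non quasi-analytic examples}

We place small ``snakes'' along an interval of homoclinic tangencies. This scheme is due to Misiurewicz \cite{Mis73} and was used in \cite{Buz,DN,BLY}. The additional point here is to give the snakes the largest amplitude that the weight allows.

\subsection{Small horseshoes}
A \emph{$(k,p,\vep)$-horseshoe} of a smooth circle map $g$ consists of $k$ disjoint closed subarcs $J_1,\dots,J_k$ of a closed arc $I$ such that:
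\begin{itemize}
\item $g^p$ maps each $J_a$ homeomorphically onto $I$;
\item $\diam g^i(\bigcup_aJ_a)\le\vep$ for $0\le i\le p$.
\end{itemize}

\begin{Lem}\label{horse}
Suppose that $g$ has a $(k,p,\vep)$-horseshoe. Let $f=g\times\dots\times g$ on $\TT^m$ and $\vep'>\sqrt m\,\vep$. Then $v_l^*(f,\vep')\ge\frac lp\log k$ and $h^*(f,\vep')\ge\frac mp\log k$.
\end{Lem}

\begin{proof}
Let $z\in J_1$ be a fixed point of $g^p$, and let $x=(z,\dots,z)$. The points $y$ with $g^{ip}y\in\bigcup_aJ_a$ for $0\le i<N$ form $k^N$ arcs, each mapped onto $I$ by $g^{Np}$. All products of $m$ such arcs lie in $B_{Np+1}(f,x,\vep')$. Points in different arcs are $(Np,\delta)$-separated, where $\delta$ is the least distance between two of the $J_a$. This gives the bound for $h^*$. For $v_l^*$, use the disk $I^l\times\{z\}^{m-l}$.
\end{proof}

\subsection{Snakes and cutoffs}
In this subsection $\cM$ is logarithmically convex and $1=M_0\le M_1$. For a smooth function $h$ on $\RR$ put
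$$\|h\|_\cM=\max\Big(\|h\|_\infty,\ \sup_{j\ge0}\|h^{(j+1)}\|_\infty/M_j\Big).$$
The sequence $(M_j)$ is nondecreasing and $M_iM_j\le M_{i+j}$. The Leibniz rule therefore gives
\begin{equation}\label{leib}
\|(h_1h_2)^{(j+1)}\|_\infty\le2^{j+1}M_j\|h_1\|_\cM\|h_2\|_\cM\qquad(j\ge0).
\end{equation}

\begin{Lem}\label{snake}
For $k\ge2$ and $0<\vep\le1$ there is a function $S$ with $\|S\|_\cM\le k/w_k(\vep)$ which maps each of $k$ subintervals of $[-\pi\vep,\pi\vep]$, with disjoint interiors, homeomorphically onto $[-\vep,\vep]$.
\end{Lem}

\begin{proof}
Put $t=\min(M_k/M_{k-1},\,k/\vep)\ge1$, $a=k/(t\vep)\ge1$ and $b=\max(1,a/2)$. We take
$$S(x)=\vep\,T_k\big(b\sin(tx/k)\big).$$
The argument of $T_k$ increases from $-1$ to $1$ on the interval $|x|\le\frac kt\arcsin\frac1b$. Since $\frac kt\arcsin\frac1b\le\frac{k\pi}{2tb}\le\pi\vep$, this gives the $k$ subintervals.

We have $|T_k|\le a^k$ on $[-b,b]$. Bernstein's inequality for trigonometric polynomials gives $\|S^{(i)}\|_\infty\le\vep a^kt^i=ka^{k-1}t^{i-1}$ for $i\ge0$. It is thus enough to check that
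$$w_k(\vep)\le a^{1-k}M_jt^{-j}\qquad\text{for all }j\ge0.$$
If $t=M_k/M_{k-1}$, the right side is smallest at $j=k-1$, where it equals $M_{k-1}(\vep/k)^{k-1}$. Otherwise $a=1$, and the right side is $M_j(\vep/k)^j$, which is nondecreasing for $j\ge k-1$. In both cases the inequality follows from (\ref{Gamma}).
\end{proof}

Assume moreover that $\cM$ is non quasi-analytic. Given $\eta>0$, put $a_0=\eta$ and $a_j=\min(\eta,2M_{j-1}/M_j)$. Let $\zeta$ be the infinite convolution of the uniform densities on the intervals $[-a_j/2,a_j/2]$. It is an even probability density, and $\|\zeta^{(j)}\|_\infty\le2^j/(a_0\cdots a_j)=O(M_j)$ by \cite[Theorem 1.3.5]{Hor}. Its support shrinks to $\{0\}$ as $\eta\to0$.

Convolving piecewise affine functions with $\zeta$, we get cutoffs of finite norm $\|\cdot\|_\cM$ supported in any given interval. In the same way we get $2\pi$-periodic functions $\varphi,\psi$ of finite norm, with $|\varphi'|\le1$, such that
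$$\varphi(x)=x,\ \ \psi(x)=0\ \text{ on }[0,\tfrac34];\qquad\varphi(x)=0,\ \ \psi(x)=x\ \text{ on }[\tfrac52,3].$$

\subsection{Proof of Theorem \ref{D}}
\emph{First step: normalization.}
Let $b=7\sqrt m$, with $m=2$ in case (ii). Replace $M_j$ by $b_1^jM_j/M_0$, where $b_1\ge2b$ is so large that the new weight has $1=M_0\le M_1$. The class $C_U^\cM$ is unchanged. From now on $w_k$, $\Gamma$ and $\|\cdot\|_\cM$ refer to the new weight. Note that $\Gamma(\vep_n)$ is at most the original $\Gamma_\cM(\vep)$ whenever $\vep\le2b\vep_n$. So lower bounds at the scales $b\vep_n$ with denominator $\Gamma(\vep_n)$ give the required inequalities for all $\vep\in[b\vep_n,2b\vep_n]$.

\emph{Second step: choice of the data.}
We choose scales $\vep_n\le1$, points $c_n$, and cutoffs $\chi_n$ with disjoint supports in $(\frac52,3)$, such that
\begin{equation}\label{cut}
\chi_n=1\text{ on }I_n:=[c_n-\pi\vep_n,c_n+\pi\vep_n],\qquad\log(n\|\chi_n\|_\cM)=o(|\log\vep_n|).
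\end{equation}
We may discard finitely many $n$. In general we fix the cutoffs first, and let $(b\vep_n)$ be a sparse enough subsequence of the given sequence. The same subsequence serves for all $m$, because the norms decrease when $b_1$ increases.

If the original weight satisfies $M_j\ge(j!)^4$, we can take $\vep_n=2^{-n}$, which covers all small $\vep$. Indeed, fix a cutoff $\chi$ supported in $(-1,1)$, equal to $1$ near $0$, with $\|\chi^{(j+1)}\|_\infty\le C(j!)^2$. Put $\chi_n(x)=\chi(n^{3/2}(x-c_n))$. The supports can be made disjoint for large $n$, since $\sum n^{-3/2}<\infty$. Moreover
$$\|\chi_n\|_\cM\le C\sup_j\frac{n^{3(j+1)/2}}{(j!)^2}\le Cn^{3/2}\exp(2n^{3/4}),$$
so (\ref{cut}) holds.

Next choose $k_n\ge2$ such that $W_n:=1/w_{k_n}(\vep_n)$ satisfies
$$\Gamma(\vep_n)\log k_n\le\log W_n\le(\Gamma(\vep_n)+1)\log k_n .$$
Let $S_n$ be given by Lemma \ref{snake} for $k_n$ and $\vep_n$, and put $H_n(x)=c_n+2\pi S_n(x-c_n)$. Then $\|H_n\|_\cM\le10k_nW_n$. Also $I_n$ contains $k_n$ disjoint closed intervals $J_{n,a}$, each mapped homeomorphically onto $I_n$ by $H_n$.

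Fix $\lambda\ge8$, and let $p_n$ be the least integer with
$$\lambda^{p_n-1}\ge20n^2\|\chi_n\|_\cM\,k_nW_n .$$
By (\ref{leib}), $\lambda^{1-p_n}\chi_nH_n$ is bounded by $n^{-2}$, and its derivative of order $j+1$ is bounded by $2^jM_jn^{-2}$. Since $W_n\ge1/(M_1\vep_n)$ and $\Gamma(\vep_n)\to\infty$, (\ref{cut}) gives $p_n\log\lambda\sim\log W_n$. Hence
\begin{equation}\label{rate}
\frac{\log k_n}{p_n}\sim\frac{\log\lambda}{\Gamma(\vep_n)} .
\end{equation}

\emph{Third step: proof of (i).}
Extend the terms $\chi_nH_n$ periodically, and define a circle map by
$$g=\lambda\varphi+\sum_n\lambda^{1-p_n}\chi_nH_n .$$
By the bounds above, $g\in C_U^\cM(\TT)$ and $|g'|\le\lambda$. The origin is fixed with multiplier $\lambda$, so $f=g\times\dots\times g$ has $R(f)=\log\lambda$. For $x\in J_{n,a}$ and $1\le i\le p_n$ we have $g^i(x)=\lambda^{i-p_n}H_n(x)$. Thus the $J_{n,a}$ form a $(k_n,p_n,2\pi\vep_n)$-horseshoe. Lemma \ref{horse} and (\ref{rate}) prove (i).

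\emph{Fourth step: proof of (ii).}
Let $\tau_i=\lambda^i-\lambda^{-i}$. For $p\ge1$ and $0\le i\le p$ we have
$$\tau_i/\tau_p\le\lambda^{i-p},\qquad\tau_{p-1}/\tau_p=\lambda^{-1}-\lambda^{-p}\tau_1/\tau_p.$$
Define $f(x,y)=(G(x)-y,\,x)$, where
$$G=(\lambda+\lambda^{-1})\varphi+2\lambda^{-1}\psi+2\sum_n\frac{\tau_1}{\tau_{p_n}}\,\chi_n\,(H_n-\lambda^{-p_n}\psi).$$
This is an area preserving diffeomorphism in $C_U^\cM(\TT^2)$. The origin is a saddle with multiplier $\lambda$, and $\|Df\|_\infty\le\lambda+C$ with $C$ independent of $\lambda$. For large $\lambda$ we thus have $R(f)\ge\log\lambda\ge(1-\eta)R(f)$. The orbits of $f$ are the sequences $(x_i,x_{i-1})$ with $x_{i+1}+x_{i-1}=G(x_i)$.

Fix $n$, and write $p=p_n$. Let $\theta_a:I_n\to J_{n,a}$ be the inverse branches of $H_n$. For any $(a_j)\in\{1,\dots,k_n\}^\ZZ$, the continuous self-map
$$(z_j)_j\mapsto\Big(\theta_{a_j}\Big(\frac{z_{j-1}+z_{j+1}}2\Big)\Big)_j$$
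of $I_n^\ZZ$ has a fixed point, by the Schauder--Tychonoff theorem. This fixed point satisfies $z_j\in J_{n,a_j}$ and $2H_n(z_j)=z_{j-1}+z_{j+1}$. Put
$$x_{jp+i}=\frac{\tau_{p-i}z_j+\tau_iz_{j+1}}{\tau_p}\qquad(0\le i\le p).$$
For $0<i<p$ the two coefficients add up to at most $2/\lambda$. So $x_{jp+i}\in[0,\frac34]$, where $G(x)=(\lambda+\lambda^{-1})x$, and the orbit relation holds at these times. It also holds at time $jp$, because
$$x_{jp+1}+x_{jp-1}=2\frac{\tau_{p-1}}{\tau_p}z_j+2\frac{\tau_1}{\tau_p}H_n(z_j)=G(z_j).$$
Any two of these sequences stay within $2\pi\vep_n$ of each other, and every itinerary $(a_j)$ occurs. Hence $h^*(f,b\vep_n)\ge(\log k_n)/p_n$, and (\ref{rate}) proves (ii). \hfill$\Box$\\

\noindent{\it Proof of Corollary \ref{E}.}\quad
By Lemma \ref{est}(ii) there is a sequence of scales along which $|\log\vep|/\Gamma_\cM(\vep)\to B(\cM)$. Theorem \ref{D}(i) gives $f\in C_U^\cM(\TT^m)$ with $R(f)>0$ and $\limsup_{\vep\to0}|\log\vep|\,h^*(f,\vep)\ge mR(f)B(\cM)$. The converse is Corollary \ref{B}. \hfill$\Box$

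\section{Analytic examples: proof of Theorem \ref{F}}

Let $g_a(x)=a\sin x$ and $c=\pi/2$. We regard $g_a$ as a map both of $\RR$ and of $\TT$. Since $|g_a'|\le a=g_a'(0)$ and $0$ is fixed, we have $R(g_a\times\dots\times g_a)=\log a$.

Let $\cA$ be the set of $a\in(8,10)$ for which the real orbit of $c$ meets $\pi\ZZ$, and hence lands on $0$. It contains $3\pi$. For $N\ge2$, let $\mathcal O_N$ be the interior of the set of $a$ for which $g_a$ has a $(2,p,t)$-horseshoe with
$$t<1/N\qquad\text{and}\qquad|\log t|>(1-2^{1-N})\,p\log a .$$

\begin{Lem}\label{dense}
For each $N$, the set $\mathcal O_N\cap\cA$ is dense in $\cA$.
\end{Lem}

\begin{proof}
Let $a_0\in\cA$, with $g_{a_0}^q(c)=0$. We write $\asymp$ for equality up to positive factors which are bounded above and below uniformly in $n$ and in $a$ near $a_0$.

No point $g_{a_0}^i(c)$ with $i\ge1$ is critical. Otherwise $g_{a_0}^{i+1}(c)=\pm g_{a_0}(c)$. As $g_{a_0}$ is odd, the sequence $(|g_{a_0}^j(c)|)_{j\ge1}$ would then be periodic, whereas it starts at $a_0$ and is eventually zero. So the even function $V_a(u)=g_a^q(c+u)$ has $V_{a_0}''(0)\ne0$. Let $s=\pm1$ be the sign of this number. There is $u_*>0$ such that, for $a$ near $a_0$,
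$$sV_a'(u)\asymp u\qquad\text{on }[0,u_*].$$

The function $a\mapsto V_a(0)$ is entire, and positive for small $a>0$. Its zero at $a_0$ is therefore isolated. Choose $\tilde c\in\{c,c-2\pi\}$ with the sign that $V_a(0)$ has for $a$ slightly larger than $a_0$. The inverse branch $\phi_a(x)=\arcsin(x/a)$ of $g_a$ is an increasing contraction of $[-2\pi,2\pi]$ fixing $0$. By bounded distortion, $(\phi_a^n)'\asymp a^{-n}$.

Fix a small $\eta>0$ and let $n$ be large. As $a$ runs from $a_0$ to $a_0+\eta$, the point $V_a(0)$ crosses the interval with endpoints $\phi_a^n(\tilde c)$ and $\phi_a^n(\tilde c-s)$. So there are a closed interval $A\subset(a_0,a_0+\eta)$ and a continuous surjection $t:A\to[0,1]$ with
$$V_a(0)=\phi_a^n(\tilde c-s\,t(a)).$$
For $a\in A$ and $v\in[-t(a),\pi/2]$, there is then a unique $U_a(v)\in[0,u_*]$ with $V_a(U_a(v))=\phi_a^n(\tilde c+sv)$. It is continuous in $(a,v)$ and increasing in $v$, and
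\begin{equation}\label{U}
U_a(v)^2\asymp a^{-n}(v+t(a)),\qquad g_a^{q+n}(c\pm U_a(v))=c+sv\pmod{2\pi}.
\end{equation}

Put $u_0=\pi/2$ and $u_{i+1}=U_a(u_i)$. These are continuous functions of $a$, and $1>u_1>u_2>\dots>0$. By the intermediate value theorem we can fix $a\in A$ with $t:=t(a)=u_N$. Modulo $2\pi$, the orbit of $c$ under $g_a^{q+n}$ is then
$$c\ \mapsto\ c-su_N\ \mapsto\ c+su_{N-1}\ \mapsto\ \cdots\ \mapsto\ c+su_0\in\pi\ZZ .$$
Thus $a\in\cA$.

Since $t\le u_i$ for $i\le N$, (\ref{U}) gives $u_{i+1}^2\asymp a^{-n}u_i$ for these $i$. Consequently
\begin{equation}\label{t}
t\asymp a^{-n(1-2^{-N})},\qquad U_a(t/2)\asymp(a^{-n}t)^{1/2}=o(t)\quad\text{as }n\to\infty .
\end{equation}
The two intervals $J_\pm=c\pm U_a([-t/2,t/2])$ are disjoint and lie in $I=[c-t/3,c+t/3]$. The map $g_a^{q+n}$ sends each of them diffeomorphically onto the arc $[c-t/2,c+t/2]$. Also $\diam g_a^i(J_+\cup J_-)<t$ for $i<q+n$. For $i\le q$ this follows from (\ref{t}). For larger $i$ it holds because $\phi_a$ is a contraction.

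The preimages of $I$ in $J_\pm$ therefore form a $(2,q+n,t)$-horseshoe, and they still do so for all nearby parameters. By (\ref{t}), $a\in\mathcal O_N$ when $n$ is large.
\end{proof}

By Lemma \ref{dense} and Baire's theorem in $\overline\cA$, some $a\in[8,10]$ belongs to every $\mathcal O_N$. For this parameter, Lemma \ref{horse} shows that the upper limits in Theorem \ref{F} are at least $l\log a\log2$ and $m\log a\log2$. The reverse inequalities are Corollary \ref{B}. \hfill$\Box$

\end{document}
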